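\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ord}{\mathrm{ord}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
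\newtheorem{mainThm}{Theorem}
\renewcommand{\themainThm}{\Alph{mainThm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\title[Zero-cycles on powers of elliptic curves]{Zero-cycles on powers of elliptic curves and their Calabi--Yau quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E_1,\dots,E_r$, with $r\ge3$, be modular elliptic curves without complex multiplication over a totally real field of odd degree. They may be congruent to one another, or equal. Let $p$ be a prime for which every $E_i[p]$ is absolutely irreducible. Using Heegner points, we show that local zero-cycles built from symbols of length $r$ can be approximated $p$-adically by global zero-cycles, under a local condition when $p=2$. This proves the $p$-part of Conjecture (E) of Colliot-Th\'el\`ene--Sansuc and Kato--Saito for the Calabi--Yau varieties $z^2=f_1(x_1)\cdots f_r(x_r)$ attached to the curves, and the full conjecture for an explicit infinite family in every dimension $r\ge3$. It also reduces the $p$-part of the conjecture for all powers of such a curve to the case of its square. No finiteness of Tate--Shafarevich groups is assumed.
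\end{abstract}

\maketitle

\section{Introduction}

We fix a totally real number field $k$ of odd degree, an integer $r\ge3$, and modular elliptic curves
\[
E_i\colon y^2=f_i(x)\qquad(1\le i\le r)
\]
over $k$, none of which has complex multiplication over $\bar k$. Repetitions are allowed. Put $A=E_1\times\dots\times E_r$, and let $Y$ be a smooth projective model of
\[
z^2=f_1(x_1)\cdots f_r(x_r).
\]
Thus $Y$ is birational to the quotient of $A$ by the group of even sign changes. This quotient has a Calabi--Yau resolution \cite{Bor,CH}.

For a smooth projective geometrically integral variety $X/k$ and a place $v$, write $X_v=X\otimes k_v$. Let $\CH_0'(X_v)$ be $\CH_0(X_v)$ if $v$ is finite, and its quotient by the norms from $\mathbb C$ if $v$ is real. Set $\widehat M=\varprojlim_n M/nM$. The Brauer--Manin pairing gives a complex
\begin{equation}\tag{E}\label{E}
\widehat{\CH_0(X)}\longrightarrow\prod_v\widehat{\CH_0'(X_v)}\longrightarrow\Hom(\Br(X),\Q/\Z).
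\end{equation}
Conjecture (E) asserts that this complex is exact. It goes back to Colliot-Th\'el\`ene--Sansuc and Kato--Saito \cite{CTSa,KS,CT}; we use the formulation in \cite[\S1.1]{Wit}. The complex is the product of its pro-$p$ parts, and we write $(\mathrm E_p)$ for the exactness of the pro-$p$ part.

Our aim is to study this conjecture for $Y$ and for $A$. Let $e_i$ be the endomorphism of $A$ that replaces the $i$-th coordinate by $0$. For a field $k'\supseteq k$, define
\[
T(A_{k'})=\Bigl(\prod_{i=1}^r(1-e_{i*})\Bigr)\CH_0(A_{k'}),\qquad
T(Y_{k'})=\ker\bigl(\deg\colon\CH_0(Y_{k'})\to\Z\bigr).
\]
The first group is the Somekawa group $K(k';E_1,\dots,E_r)$ of \cite{Som}, by \cite{RS}. For $X\in\{A,Y\}$, let $T'(X_v)$ be the image of $T(X_v)$ in $\CH_0'(X_v)$. Our hypothesis at a prime $p$ is
\begin{equation}\tag{irr.}\label{irr}
E_i[p]\text{ is an absolutely irreducible $G_k$-module for every }i.
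\end{equation}
When $p=2$ we also need one of the following local conditions.

\smallskip
\noindent$(\mathrm{loc}_A)$\; At each finite place of $k$, some $E_i$ has good or split multiplicative reduction. At each real place $v$, some $E_i(k_v)$ is connected.

\smallskip
\noindent$(\mathrm{loc}_Y)$\; For each finite place $v$ there is an $i$ such that either $v\nmid2$ and $j(E_i)$ is integral at $v$, or $j(E_i)$ is a non-integral square in $k_v$.

\begin{mainThm}\label{thmA}
Let $X\in\{A,Y\}$ and let $p$ be a prime satisfying \eqref{irr}. If $p=2$, assume $(\mathrm{loc}_X)$. Then the map
\[
\varprojlim_m T(X)/p^m\longrightarrow\prod_v\varprojlim_m T'(X_v)/p^m
\]
is surjective.
\end{mainThm}

\begin{cor}\label{cor:CY}
The variety $Y$ satisfies $(\mathrm E_p)$ for every odd $p$ for which \eqref{irr} holds. If \eqref{irr} holds for all $p$ and $(\mathrm{loc}_Y)$ holds, then Conjecture \textup{(E)} is true for $Y$.
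\end{cor}

\begin{cor}\label{cor:prod}
Assume \eqref{irr}. If $p=2$, assume that any three of the curves satisfy $(\mathrm{loc}_A)$. Then $(\mathrm E_p)$ holds for $A$ if and only if it holds for the surfaces $E_i\times E_j$ with $i<j$. In particular, when all the $E_i$ equal $E$, it holds for $E^r$ if and only if it holds for $E\times E$.
\end{cor}

\begin{rem}
Let $k=\Q$. For odd $p$, hypothesis \eqref{irr} says that no $E_i$ has a rational $p$-isogeny, so it holds for all $p>163$ by \cite{Maz}. Now let $y^2=f(x)$ have $j$-invariant $a/4$, where $a$ is an integer with $a\equiv1\bmod 8$. This curve satisfies $(\mathrm{loc}_Y)$. By \cite{Maz} and Hilbert's irreducibility theorem, it satisfies \eqref{irr} for all $p$ when $a$ lies outside a set of density zero. For these $f$, Conjecture (E) is true for $z^2=f(x_1)\cdots f(x_r)$ in every dimension $r\ge3$.
\end{rem}

\begin{rem}
These results fall short of Conjecture (E) for all $A$ and $Y$. We do not treat primes at which some $E_i[p]$ is reducible, nor $p=2$ without the local condition. We also do not prove the conjecture for $E\times E$; see Remark~\ref{rem:r2}. Finally, Theorem~\ref{thmA} makes no claim about the size of its target. The local groups are known to vanish in several cases, recalled in \S\ref{ss:related}, and the theorem removes the need to compute them in the remaining ones.
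\end{rem}

\subsection{Strategy}
The groups $T(X_v)$ are generated by norms of symbols $\{P_1,\dots,P_r\}$. If Theorem~\ref{thmA} failed, all global symbols would satisfy a non-trivial reciprocity law. We exclude such a law with points defined over ring class fields of an auxiliary CM field $K$.

We first choose ring class characters $\chi_1,\dots,\chi_r$ of order prime to $p$, with product $1$, at which the Heegner points do not vanish. Since $r\ge3$, we can arrange that the modules $E_i[p]\otimes\chi_i^{\pm1}$ are pairwise non-isomorphic, even if the curves coincide. Their Selmer groups can then be modified independently.

Next we pass to abelian $p$-extensions $L/K$. Characters of $\Gal(L/K)$ are congruent to the trivial character, and this forces the Heegner points to be non-zero at most of them. When the relevant Selmer groups have dimension one, the Mordell--Weil groups modulo $p$ contain ideals of the group algebra of more than half its dimension. Two such ideals cannot annihilate each other. The reciprocity law therefore imposes a relation on the generators of the Selmer groups, and we violate this relation by enlarging $L$.

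\subsection{Related work}\label{ss:related}
Conjecture (E) holds for curves whose Jacobian has finite Tate--Shafarevich group \cite{SSai}, and for many rationally connected varieties \cite{HW}. For K3 surfaces, Ieronymou \cite{Ier} obtained results conditional on the corresponding conjecture for rational points. Gazaki \cite{Gaz} and Gazaki--Love \cite{GL} found unconditional cases of the $p$-primary statement for self-products of CM elliptic curves and their Kummer surfaces. These two papers are the closest to ours. The existence of zero-cycles of degree one on the surfaces $z^2=f_1(x_1)f_2(x_2)$ is studied in \cite{CTSS}, and Hasse principles for such surfaces are proved in \cite{CTSk}. Balestrieri \cite{Bal} transfers Conjecture (E) to symmetric powers of varieties whose Brauer group is finite modulo constants.

On the local side, Raskind--Spiess \cite{RS} control Somekawa groups in the case of ordinary or split multiplicative reduction. Gazaki--Hiranouchi \cite{GH} prove $p$-divisibility over unramified extensions of $\Q_p$, for odd $p$ and curves of good reduction of which at most one is supersingular. These results do not apply to a power of a curve at a supersingular prime.

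Our modification of Selmer groups at inert primes is the method of Kolyvagin \cite{Kol}, in the form given to it in \cite{MR,How}. \c Ciperiani--Wiles \cite{CW} used the size of Heegner modules to realize Selmer classes by points. Congruences at characters close to the trivial one are used in \cite{BCGS}, and Kriz--Nordentoft \cite{KN} propagate non-vanishing to tamely ramified characters of $p$-power order; Lemma~\ref{lem:spread} is an argument of this kind. Proposition~\ref{prop:CV} adapts an argument of Cornut--Vatsal \cite{CV2}.

\section{Symbols}

\subsection{Generators}\label{ss:gen}
A rational map $\varphi$ between smooth projective varieties induces, through the closure of its graph, a map $\varphi_*$ on $\CH_0$. By the moving lemma, $\varphi_*$ is determined by its effect on the closed points of any dense open set. Since $\CH_0$ and $\Br$ are birational invariants, we may assume that $Y$ contains the smooth locus of the normal double cover of $(\PP^1)^r$ defined by its equation.

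Let $D$ be the split torus of tuples $d=(d_1,\dots,d_r,c)$ with $c^2=\prod d_i$. For $d\in D(k')$, let $E_i^d$ be the curve $d_iy^2=f_i(x)$ over $k'$, and consider
\[
\rho_d\colon E_1^d\times\dots\times E_r^d\dashrightarrow Y_{k'},\qquad (x_i,y_i)_i\mapsto(x_1,\dots,x_r,\,c\,y_1\cdots y_r).
\]
Up to isomorphism, these data depend only on $d$ modulo the elements $(u_1^2,\dots,u_r^2,\prod u_i)$ with $u_i\in k'^\times$. Such elements form an open subgroup of $D(k')$ when $k'$ is a local field. When $X=A$, we allow only $d=1$ and let $\rho_1$ be the identity of $A$.

\begin{de}
For $P_i\in E_i^d(k')$, put
\[
\{P_1,\dots,P_r\}_d=\rho_{d*}\bigl(([P_1]-[0])\times\dots\times([P_r]-[0])\bigr)\in T(X_{k'}).
\]
\end{de}

The symbol is multilinear, because $P\mapsto[P]-[0]$ is a homomorphism to $\CH_0(E_i^d)$. If $k''/k'$ is finite and $P_1\in E_1^d(k'')$, the projection formula gives
\begin{equation}\label{eq:proj}
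N_{k''/k'}\{P_1,P_2,\dots,P_r\}_d=\{\Tr_{k''/k'}P_1,P_2,\dots,P_r\}_d .
\end{equation}
The same holds in the other variables.

\begin{lem}\label{lem:gen}
The group $T(X_v)$ is generated by the norms of symbols over finite extensions of $k_v$. If $X=Y$, a symbol vanishes as soon as one of its entries is killed by $2$.
\end{lem}

\begin{proof}
For $X=A$, apply $\prod(1-e_{i*})$ to a closed point.

Let $X=Y$ and let $Q\in E_i^d[2](k')$. The divisor on which the $i$-th coordinate equals $Q$ maps to a component of the ramification divisor of the double cover. On this divisor, $\rho_d$ factors generically through the remaining coordinates $(x_j)_{j\ne i}\in(\PP^1)^{r-1}$. Hence $\rho_{d*}$ kills every zero-cycle of degree $0$ on the divisor, which proves the second assertion. Taking $Q=0$, we also see that $\rho_{d*}[0]$ is the base change of a class $o\in\CH_0(Y)$ of degree one that does not depend on $d$.

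A $k'$-point $x=(x_1,\dots,x_r,z)$ with $z\ne0$ is $\rho_d(P_1,\dots,P_r)$, where $d=(f_1(x_1),\dots,f_r(x_r),z)$ and $P_i=(x_i,1)$. Write $[P_i]=([P_i]-[0])+[0]$ and expand the product. This gives $[x]=o+\{P_1,\dots,P_r\}_d$, and the moving lemma completes the proof.
\end{proof}

\subsection{Local computations}

\begin{lem}\label{lem:local}
Let $p$ be a prime, and assume $(\mathrm{loc}_X)$ if $p=2$.
\begin{enumerate}
\item[(i)] We have $T'(X_v)/p=0$ if $v$ is real, or if $v\nmid2p$ and all the $E_i$ have good reduction at $v$.
\item[(ii)] For finite $v$, the group $T(X_v)/p$ is generated by the elements $N_{k''/k_v}\{P_1,\dots,P_r\}_d$, where $k'/k_v$ is finite, $d$ is defined over $k'$, $k''/k'$ is a quadratic field extension, and $P_i\in E_i^d(k'')$.
\end{enumerate}
\end{lem}

\begin{proof}
We use twice the following fact: for a curve with good reduction, the trace from an unramified extension is surjective.

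(i) If $v$ is real, then $T'(X_v)$ is killed by $2$, so we may take $p=2$. The real points of an elliptic curve are generated by the identity component, which is divisible, and the $2$-torsion. The claim follows from $(\mathrm{loc}_A)$ if $X=A$, and from Lemma~\ref{lem:gen} if $X=Y$.

Let $v\nmid2p$ be a place of good reduction, and consider a symbol over $k'$. Suppose that some $d_i$ has odd valuation. Then $X=Y$ and $E_i^d$ has type $\mathrm I_0^*$, so $E_i^d(k')$ is the sum of its $2$-torsion and a $p$-divisible group. Hence the symbol is divisible by $p$. Otherwise all the $E_i^d$ have good reduction. Then $P_2$ becomes divisible by $p$ in an unramified extension, $P_1$ is a trace from that extension, and we apply \eqref{eq:proj}.

(ii) For a curve $E/k'$, let $N(E)\subseteq E(k')$ be the subgroup generated by the traces from all quadratic field extensions. It contains $2E(k')$, so \eqref{eq:proj} settles the case of odd $p$. For $p=2$, it suffices to find one $E=E_i^d$ with $E(k')=N(E)$, or with $E(k')=N(E)+E[2](k')$ if $X=Y$.

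We have $E(k')=N(E)$ for good reduction. The same holds for a Tate curve, since the norm groups of two distinct quadratic extensions generate $k'^\times$. This settles $X=A$. If $v\nmid 2$ and $E$ has additive, potentially good reduction, then the pro-$2$ part of $E(k')$ embeds in the component group and is killed by $2$.

Finally, suppose that $j(E)$ is a non-integral square, and let $q$ be the Tate parameter. Then $q$ is a square in $k'$, because $qj=E_4^3\prod(1-q^n)^{-24}$ and $E_4\in1+240q\Z[[q]]$ is a square. We may assume that $E$ is the twist of the Tate curve by a quadratic field extension $k''/k'$. Then
\[
E(k')=\{u\in k''^\times: N_{k''/k'}u\in q^\Z\}/q^\Z .
\]
The traces from $k''$ give all $u$ of norm $1$, by Hilbert's Theorem 90. Together with the $2$-torsion point $\sqrt q$, they generate $E(k')$.
\end{proof}

\section{Heegner points over auxiliary extensions}\label{sec:heeg}

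\subsection{The setting}\label{ss:setting}

\begin{lem}\label{lem:ell}
There are infinitely many primes $\ell$, split completely in $k$, with the following property. There exist integers $b_1,\dots,b_r$ prime to $\ell$, with sum $0$, such that $\pm b_1,\dots,\pm b_r$ lie in $2r$ distinct cosets of $\langle p\rangle$ in $\F_\ell^\times$.
\end{lem}

\begin{proof}
Let $\tilde k$ be the normal closure of $k$, and let $m>r^2$ be a prime unramified in $\tilde k(\sqrt p,\sqrt{-1})$. Since $\tilde k(\sqrt p)$ is real and $m$ is odd, the field $\tilde k(\mu_m,p^{1/2m})$ does not contain $\sqrt{-1}$. So infinitely many primes $\ell\equiv3\bmod4$ split completely in this field. For such $\ell$, the order of $\langle p\rangle$ is odd and at most $(\ell-1)/2m$. In particular $-1\notin\langle p\rangle$.

As $r\ge3$, each condition $b_i=0$, and each condition $b_i=\pm p^nb_j$ with $i<j$, defines a hyperplane in the space $\{b\in\F_\ell^r:\sum b_i=0\}$. There are fewer than $\ell$ such hyperplanes, so they do not cover this space.
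\end{proof}

From here to the end of \S\ref{ss:recip} we work in the following setting. Let $F\ne\Q$ be a totally real field of odd degree and $K/F$ a totally imaginary quadratic extension. The letters $E_1,\dots,E_r$ now denote modular elliptic curves over $F$ without complex multiplication, and $\pi_i$ is the automorphic representation of $E_i$. We assume:
\begin{enumerate}
\item[(H1)] each $E_i[p]$ is an absolutely irreducible $G_K$-module;
\item[(H2)] for each $i$, the set $\Sigma_i$ of finite places $w$ of $F$ that do not split in $K$ and satisfy $\Hom_{K_w^\times}(\pi_{i,w},\mathbb C)=0$ has even cardinality;
\item[(H3)] there is a place $\fp$ of $F$, split in $K$ and of good reduction for all $E_i$, such that $F_\fp=\Q_\ell$ for a prime $\ell>p+1$ as in Lemma~\ref{lem:ell}.
\end{enumerate}
By the theorem of Tunnell and Saito \cite{Tun,HSai}, if $w\in\Sigma_i$, then $\pi_{i,w}$ is a discrete series representation and its Jacquet--Langlands transfer has a non-zero $K_w^\times$-fixed vector.

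We fix a finite set $S$ of finite places of $F$ with $\fp\notin S$. We require that $S$ contains the places above $p$, the places ramified in $K$ and the places of bad reduction, and that the $S$-class groups of $F$ and $K$ are trivial.

\subsection{An initial non-vanishing result}
Let $\TT$ be the torus $K^\times/F^\times$ over $F$, and let $C=\prod C_w$ be the maximal compact subgroup of $\TT(\A_f)$. We have $C_w=\TT(F_w)$ for non-split $w$, and $C_\fp=\Z_\ell^\times$. The group $\TT(F)\cap C$ is finite. Therefore
\[
\cG=\TT(F)\backslash\TT(\A_f)/C^\fp
\]
has finite torsion subgroup $\cG_0$, and $\cG/\cG_0\cong\Z_\ell$. Let $K_\infty/K$ be the corresponding $\Z_\ell$-extension. It is unramified outside $\fp$, and every place of $K$ that is non-split over $F$ splits completely in it.

Fix $i$ and drop it from the notation. By (H2), there is an incoherent quaternion algebra $\B$ ramified exactly at $\Sigma$ and the infinite places. Let $X_U/F$ be its Shimura curves. By \cite[\S\S3.1--3.2]{YZZ}, the morphisms $X_U\to E$ normalized by the Hodge class span a $\Q$-model $\pi^\B=\bigotimes_w\pi_w^\B$ of the transfer of $\pi$ to $\B^\times$. An embedding $\A_K\to\B$ gives a CM point $x\in\varprojlim X_U(K^{\rm ab})$, on which $\Gal(K^{\rm ab}/K)$ acts through the reciprocity map and right translation.

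Choose a non-zero vector $\varphi=\otimes\varphi_w\in\pi^\B$ as follows. For $w\ne\fp$, the vector $\varphi_w$ is fixed by $C_w$. It exists by the choice of $\B$ if $w$ is non-split, and we take a new vector if $w$ splits. For inert $w\notin S$, we take the vector fixed by the maximal compact subgroup containing $C_w$. At $\fp$, identify $\TT$ with the diagonal torus, and let $\varphi_\fp$ be the vector whose Kirillov function is $1_{\Z_\ell^\times}$. It is a rational combination of translates of the spherical vector.

The torsion subgroup of $E(K^{\rm ab})$ is finite by \cite{Ser}; let $t$ be its order. Replacing $\varphi$ by a multiple, we assume that it is $t$ times a morphism $X_U\to E$. Linear relations between its translates in $\pi^\B$ then hold exactly on CM points. Put $x_a=x\cdot\left(\begin{smallmatrix}1&\ell^{-a}\\0&1\end{smallmatrix}\right)_\fp$.

We use the following result of Cornut and Vatsal. An element of $\Gal(K^{\rm ab}/K)$ is called \emph{$\fp$-rational} if it comes from an id\`ele whose $\fp$-component lies in $K^\times F_\fp^\times$.

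\begin{thm}[{\cite[Theorem 3.5]{CV}}]\label{thm:CV}
Let $\mathfrak R\subset\Gal(K^{\rm ab}/K)$ be a finite set whose elements are pairwise distinct modulo $\fp$-rational elements. Let $\fv$ be a place inert in $K$ at which $\B$ is split and $U$ is maximal. Then all but finitely many $x'$ in a $\fp$-isogeny class of CM points on $X_U$ have the following property. Let $(s_\sigma)_{\sigma\in\mathfrak R}$ be supersingular points modulo $\fv$, with $s_\sigma$ on the same geometric component as the reduction of $\sigma x'$. Then $(s_\sigma)$ is the reduction of $(\sigma gx')_{\sigma}$ for some $g\in\Gal(K^{\rm ab}/K)$.
\end{thm}

\begin{prop}\label{prop:CV}
For all large $a$, the point $\varphi(x_a)$ has a non-zero component at every character of $\Gal(K_\infty/K)$ whose restriction to $C_\fp$ has conductor $\ell^a$.
\end{prop}

\begin{proof}
Let $\mathfrak R$ be a set of lifts of the elements of $\cG_0$. Suppose that an element of $\cG_0$ is represented by $u\in\TT(\A_f)$ with $u_\fp=1$. Some power $u^n$ lies in $\TT(F)C^\fp$, and looking at the $\fp$-component shows that $u^n\in C^\fp$. Since $\TT(\A_f^\fp)/C^\fp$ is torsion-free, $u\in C^\fp$. Thus Theorem~\ref{thm:CV} applies to $\mathfrak R$.

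Put $y_a=\sum_{\sigma\in\mathfrak R}\sigma\varphi(x_a)\in E(K_\infty)$. The morphism $\varphi$ is non-constant on each geometric component, since $G_F$ permutes the components transitively. For almost all $\fv$, its reduction is non-constant on each component, of degree at most $\deg\varphi$. The number of supersingular points on each component tends to infinity with the norm of $\fv$. We may therefore fix an inert $\fv$ such that $\varphi$ takes more than $t$ values on the supersingular points of each component. Vary one of the $s_\sigma$ in Theorem~\ref{thm:CV}. For large $a$, this shows that $y_a$ has more than $t$ Galois conjugates, so it is not torsion.

The translate of $\varphi_\fp$ defining $\varphi(x_a)$ has Kirillov function $u\mapsto e^{2\pi i u/\ell^a}1_{\Z_\ell^\times}(u)$. For $a\ge2$, this is a combination of characters of conductor exactly $\ell^a$. So $y_a$ has components only at the characters in the statement. These characters all have the same order and are therefore conjugate over $\Q$. Hence each of them occurs in $y_a$, and so in $\varphi(x_a)$.
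\end{proof}

Fix an $a\ge 2$ that is large enough for all the $E_i$, and a character $\chi$ as in Proposition~\ref{prop:CV}, with values in $\bar\Z_p^\times$. Let $H$ be the field it cuts out, and put
\[
\Delta=\Gal(H/K),\qquad \chi_i=\chi^{b_i},\qquad\kappa=\F_p(\chi).
\]
Then $\chi_1\cdots\chi_r=1$.

Let $\fn$ be a square-free product of primes $\fq\notin S$ inert in $K$. Translating $x_a$ at each $\fq\mid\fn$ to a neighbouring vertex of the Bruhat--Tits tree, and applying $\varphi$, gives a Heegner point $y_i[\fn]\in E_i(K[\fn])$. Here $K[\fn]$ corresponds to the subgroup of $C$ obtained by replacing $C_\fp$ with $1+\ell^a\Z_\ell$, and each $C_\fq$ with the image of $1+\fq\mathcal O_{K,\fq}$. This subgroup meets $\TT(F)$ trivially. Hence $\Gal(K[\fn\fq]/K[\fn])$ permutes the $\mathrm N\fq+1$ neighbouring vertices simply transitively, and
\begin{equation}\label{eq:norm}
\Tr_{K[\fn\fq]/K[\fn]}\,y_i[\fn\fq]=a_\fq(E_i)\,y_i[\fn].
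\end{equation}

\subsection{Characters of $p$-power order}
We say that a prime $\fq\notin S$ of $F$ has \emph{depth $N$} if it is inert in $K$, $p^N$ divides $\mathrm N\fq+1$, and every element of $\mathcal O_{K,S}^\times$ is a $p^N$-th power in $\mathcal O_K/\fq$. In that case, a surjection
\[
(\mathcal O_K/\fq)^\times/(\mathcal O_F/\fq)^\times\to\Z/p^N
\]
extends to an id\`ele class character that is trivial on $K_w^\times$ for $w\in S$ and on the units away from $\fq$. It is also trivial on $\A_F^\times$. Both statements use our assumption on $S$-class groups. We obtain cyclic extensions $L_{\fq,j}\subseteq K[\fq]$ of $K$, of degree $p^j$, for $j\le N$. They are Galois over $F$, totally ramified at $\fq$ and unramified elsewhere. The places above $S$, and the inert primes other than $\fq$, split completely in them.

Let $L$ be a compositum of fields $L_{\fq,j(\fq)}$ with $j(\fq)\ge2$, where $\fq$ runs through the prime divisors of some $\fn$. Put $G=\Gal(L/K)$ and $y_{i,L}=\Tr_{K[\fn]/LH}\,y_i[\fn]$. Let $\nu_i(L)$ be the proportion of the characters $\psi$ of $G$ for which $y_{i,L}$ has a non-zero $\chi_i^{-1}\psi$-component.

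\begin{de}
The field $L$ is \emph{admissible} if every $\fq\mid\fn$, viewed as a prime of $K$, splits completely in all the fields $K(E_i[p])$, and if
\[
\nu_i(L)-2\sum_{\fq\mid\fn}p^{-j(\fq)}>\tfrac12\qquad\text{for all }i.
\]
\end{de}

By Proposition~\ref{prop:CV}, the field $K$ itself is admissible.

\begin{lem}\label{lem:spread}
Let $L$ be admissible and let $e\ge1$. There is an $N$ with the following property. Let $\fq\nmid\fn$ have depth $N$, split completely in all the $K(E_i[p])/K$, and satisfy $p^e\nmid a_\fq(E_i)$ for all $i$. Then $LL_{\fq,j}$ is admissible for some $j$ with $2\le j\le N$.
\end{lem}

\begin{proof}
Put $L'=LL_{\fq,N}$, so that $\Gal(L'H/K)=\Delta\times G\times\langle\gamma\rangle$. As $\ell$ does not divide the order of $\mathrm{GL}_2(\F_p)$, the module $E_i[p]$ remains irreducible over $H$. Since $L'H/H$ is a $p$-extension, $E_i(L'H)$ has no $p$-torsion.

Fix $i$ and a character $\psi$ counted by $\nu_i(L)$. Apply $\sum_{\sigma\in\Delta\times G}\chi_i\psi^{-1}(\sigma)\sigma$ to $y_{i,L}$ and $y_{i,L'}$. This gives
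\[
0\ne y\in E_i(LH)\otimes\bar\Z_p,\qquad y'\in E_i(L'H)\otimes\bar\Z_p .
\]
Let $Z_\psi$ be the set of characters $\theta\ne1$ of $\langle\gamma\rangle$ at which $y'$ vanishes. The element
\[
y''=\prod_{\theta\notin Z_\psi,\ \theta\ne1}(\gamma-\theta(\gamma))\,y'
\]
is fixed by $\gamma$, so it lies in $E_i(LH)\otimes\bar\Z_p$. By \eqref{eq:norm},
\[
a_\fq(E_i)\,y=\prod_{\theta\ne1}(\gamma-\theta(\gamma))\,y'=\prod_{\theta\in Z_\psi}(1-\theta(\gamma))\,y''.
\]
It follows that $\sum_{\theta\in Z_\psi}\ord_p(1-\theta(\gamma))\le c$, where $c$ depends only on $L$ and $e$.

The valuations $\ord_p(1-\theta(\gamma))$ for $\theta$ of exact order $p^s$ are equal and have sum $1$. So if $\delta_s$ is the proportion of these $\theta$ that lie in $Z_\psi$, then $\sum_s\delta_s\le c$. Among the characters of order dividing $p^j$, the proportion lying in $Z_\psi$ is at most $\sum_{s\le j}p^{s-j}\delta_s$. Summing over $j$, averaging over $\psi$ and summing over $i$, we find
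\[
\sum_{j=1}^N\sum_{i=1}^r\max\bigl(0,\nu_i(L)-\nu_i(LL_{\fq,j})\bigr)\le2rc .
\]
For some $j>N/2$ the inner sum is at most $4rc/N$. This $j$ has the required property when $N$ is large.
\end{proof}

\section{Modifying Selmer groups}

\subsection{Definitions}
Put $M_i=E_i[p]\otimes\kappa(\chi_i)$ and $M_i'=E_i[p]\otimes\kappa(\chi_i^{-1})$. These modules are Cartier dual under the Weil pairing. Fix a complex conjugation $\tau\in G_F$. Its action on $E_i[p]$ exchanges $M_i$ and $M_i'$. We obtain a $\kappa$-linear isomorphism $u\mapsto u^\tau$ from $H^1(K,M_i)$ to $H^1(K,M_i')$, given by $u^\tau(g)=\tau u(\tau g\tau)$.

Through the Kummer map, we view
\[
W_i=\Bigl(\bigoplus_{u\mid S}E_i(H_u)\otimes\kappa(\chi_i)\Bigr)^\Delta
\]
as a subspace of $\bigoplus_{w\mid S}H^1(K_w,M_i)$. Under the sum $\langle\ ,\ \rangle_S$ of the local Tate pairings, its annihilator is the analogous space for $M_i'$. We write $\loc$ for localization at the places above $S$.

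Let $L$ be admissible, ramified at the primes dividing $\fn$. For $\fq\mid\fn$, the group $G_{K_\fq}$ acts trivially on $M_i$. A class in $H^1(K_\fq,M_i)$ is \emph{transverse} if it becomes trivial over the completion of $L$. The transverse classes form a complement to the unramified ones. They are the classes $\xi\otimes m$, where $\xi$ is a fixed character of order $p$. Since $\xi$ lifts to $\Z/p^2$, we have $\xi\cup\xi=0$, even for $p=2$. Hence the transverse subspaces for $M_i$ and $M_i'$ are exact annihilators of each other.

\begin{de}
Let $U_i(L)\subseteq H^1(K,M_i)$ be the space of classes that are transverse at the primes dividing $\fn$ and unramified at all other places outside $S$. Put
\[
\Sel_i(L)=\{u\in U_i(L):\loc(u)\in W_i\}.
\]
We call $L$ \emph{minimal} if $\dim_\kappa\Sel_i(L)=1$ for all $i$.
\end{de}

There is no condition above $\fp$, where the local cohomology vanishes because $\chi_i$ is ramified. The spaces $U_i(L)^\tau$ and $\Sel_i(L)^\tau$ are the corresponding groups for $M_i'$. By Poitou--Tate duality, $\loc\,U_i(L)$ is the exact annihilator of $\loc\,U_i(L)^\tau$.

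\subsection{Points and Selmer classes}
The Kummer map identifies
\[
\cP_i(L)=\bigl(E_i(LH)\otimes\kappa(\chi_i)\bigr)^\Delta
\]
with a $\kappa[G]$-submodule of $H^1(L,M_i)$. Let $\cN_i(L)\subseteq\cP_i(L)$ consist of the classes that are trivial at all places above $\fn$. Since $M_i^{G_L}=0$, restriction identifies $H^1(K,M_i)$ with $H^1(L,M_i)^G$.

\begin{lem}\label{lem:big}
If $L$ is admissible, then $\dim_\kappa\cN_i(L)>|G|/2$ and
\[
0\ne\cN_i(L)^G\subseteq\Sel_i(L).
\]
\end{lem}

\begin{proof}
Since $p\nmid|\Delta|$, the dimension of $\cP_i(L)$ is the multiplicity of $\chi_i^{-1}$ in $E_i(LH)\otimes\bar\Q_p$. This is at least $\nu_i(L)|G|$. There are $|G|p^{-j(\fq)}$ places of $L$ above $\fq$, and each imposes at most two linear conditions. The first assertion now follows from admissibility.

As $G$ is a $p$-group, $\cN_i(L)^G\ne0$. Consider a class in this space as an element of $H^1(K,M_i)$. It is transverse at $\fn$ by definition. Its localization lies in $W_i$ because $S$ splits in $L/K$. It is unramified at the remaining places, because $L/K$ is unramified there.
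\end{proof}

\subsection{Adding a prime}

\begin{lem}\label{lem:cheb}
Let $L$ be admissible, and let $\epsilon_i\colon U_i(L)\to M_i$ be arbitrary $\kappa$-linear maps. There are an admissible field $L'=LL_{\fq,j}$, with $\fq\nmid\fn$, and a Frobenius element $\Fr\in G_K$ at $\fq$, such that
\[
u(\Fr)=\epsilon_i(u),\qquad u^\tau(\Fr)=\tau\epsilon_i(u)\qquad\text{for all $i$ and all }u\in U_i(L).
\]
\end{lem}

\begin{proof}
Let $\Omega_0$ be the field generated over $K$ by all the $E_i[p]$ and all $p$-power roots of elements of $\mathcal O_{K,S}^\times$. It contains $\mu_{p^\infty}$. Put $\Omega=\Omega_0H$. Since $\ell>p+1$, we have $\Gal(\Omega/K)=\Gal(\Omega_0/K)\times\Delta$.

The group $\Delta$ has order prime to $p$ and no invariants on $M_i$ or $M_i'$. So the cohomology classes of these modules restrict injectively to $G_\Omega$. By (H1), each $M_i$ and $M_i'$ is a simple $\F_p[G_K]$-module with endomorphism ring $\kappa$. By Lemma~\ref{lem:ell}, these $2r$ modules are pairwise non-isomorphic, already as $\F_p[\Delta]$-modules. Consequently the evaluation map
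\[
G_\Omega\to\bigoplus_i\Hom_\kappa(U_i(L),M_i)\oplus\Hom_\kappa(U_i(L)^\tau,M_i')
\]
is surjective. Indeed, its image is an $\F_p[G_K]$-submodule, and a proper submodule would be killed by evaluation at some non-zero class. Let $G_{\Omega'}$ be the kernel. Consider the coset of those $g\in G_\Omega$ with $u(g)=\epsilon_i(u)$ and $u^\tau(g)=0$ for all $i$ and $u$. For $g$ in this coset, $(\tau g)^2=(\tau g\tau)g$, so
\[
u\bigl((\tau g)^2\bigr)=\epsilon_i(u),\qquad u^\tau\bigl((\tau g)^2\bigr)=\tau\epsilon_i(u).
\]

The group $G_{\Omega'}$ contains a term of the derived series of an open subgroup of $G_K$. By \cite{Ser}, it acts on $T_pE_i$ through an open subgroup of $\mathrm{SL}_2(\Z_p)$. Thus the trace of $\tau g$ on $T_pE_i$ vanishes only for $g$ in a subset of measure zero of the coset. Fix $g$ for which all $r$ traces are non-zero, and choose $e$ so that $p^e$ divides none of them.

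Take $N$ as in Lemma~\ref{lem:spread}. By Chebotarev's theorem, there is a prime $\fq$ of $F$ with a Frobenius element as close to $\tau g$ as we wish. Since $\tau g$ acts on $\Omega$ as $\tau$, such a prime has depth $N$ and satisfies the other hypotheses of that lemma. We take for $\Fr$ the square of this Frobenius element.
\end{proof}

\begin{prop}\label{prop:move}
\begin{enumerate}
\item[(i)] A minimal admissible field exists.
\item[(ii)] Let $L$ be minimal, with $\Sel_i(L)=\kappa z_i$, and let $a_i\in W_i$ be arbitrary. There is a minimal field $L'=LL_{\fq,j}$ such that each $\Sel_i(L')$ has a generator $z_i'$ with
\[
\loc(z_i')\in a_i+\kappa\,\loc(z_i).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $L'$ be obtained from maps $\epsilon_i$ by Lemma~\ref{lem:cheb}. The transverse conditions at $\fn$ are the same for $L$ and $L'$. For $c\in\Sel_i(L')$ and $m\in M_i$, let $t_c(m)$ be the local pairing at $\fq$ of $c$ with the unramified class taking the value $\tau m$ at $\Fr$. Global reciprocity gives
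\begin{equation}\label{eq:rec}
\langle\loc(c),\loc(u^\tau)\rangle_S+t_c(\epsilon_i(u))=0\qquad(u\in U_i(L)).
\end{equation}
In particular, $t_c$ vanishes on $\epsilon_i(\Sel_i(L))$. If $t_c=0$, then $c$ is both unramified and transverse at $\fq$, so $c\in\Sel_i(L)$ and $\epsilon_i(c)=0$. Writing $s$ for the rank of $\epsilon_i$ on $\Sel_i(L)$, we obtain
\[
\dim\Sel_i(L')\le(\dim\Sel_i(L)-s)+(2-s).
\]
Choose $s=\min(2,\dim\Sel_i(L))$ for every $i$. Then a dimension that is at least two decreases, and a dimension equal to one does not increase. No dimension becomes zero, by Lemma~\ref{lem:big}. Starting from $K$, this proves (i).

For (ii), choose a basis $m_1,m_2$ of $M_i$ and a linear form $\alpha$ on $U_i(L)$ with $\alpha(z_i)=1$. Put
\[
\epsilon_i(u)=\alpha(u)\,m_1+\langle a_i,\loc(u^\tau)\rangle_S\,m_2 .
\]
Then $\epsilon_i(z_i)=m_1$, so $L'$ is minimal. Moreover $t_c(m_1)=0$, and $c\mapsto t_c(m_2)$ is injective. Let $z_i'$ be the generator with $t_{z_i'}(m_2)=-1$. By \eqref{eq:rec}, the element $\loc(z_i')-a_i$ of $W_i$ annihilates $\loc\,U_i(L)^\tau$. It therefore lies in $W_i\cap\loc\,U_i(L)=\kappa\,\loc(z_i)$.
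\end{proof}

\section{Approximation of zero-cycles}

\subsection{Reciprocity laws for symbols}\label{ss:recip}
We keep the setting of \S\ref{ss:setting}. Suppose that for each $w\in S$ and each finite extension $F'/F_w$ we are given a multilinear map
\[
\lambda_{F'}\colon E_1(F')\times\dots\times E_r(F')\to\F_p,
\]
compatibly with $F_w$-isomorphisms. We call $\lambda$ a \emph{reciprocity law} if, for every finite extension $K'/K$ and all $P_i\in E_i(K')$,
\[
\sum_{u\mid S}\lambda_{K'_u}(P_1,\dots,P_r)=0 .
\]

\begin{thm}\label{thm:recip}
If $\lambda$ is a reciprocity law, then $\lambda_{K_w}\ne0$ for at most two of the places $w\in S$ that do not split in $K$.
\end{thm}

We first translate the hypothesis. Summing the $\lambda_{H_u}$ and extending scalars gives a $\kappa$-multilinear form $\Lambda\colon W_1\times\dots\times W_r\to\kappa$. For admissible $L$, choose one place of $L$ above each place of $K$ over $S$. This defines a map $\loc\colon\cP_i(L)\to W_i$, which agrees with the earlier one on $G$-invariant classes. The places over $S$ split completely in $L/K$, so the reciprocity law over $LH$ reads
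\begin{equation}\label{eq:law}
\sum_{\gamma\in G}\Lambda\bigl(\loc(\gamma P_1),\dots,\loc(\gamma P_r)\bigr)=0\qquad(P_i\in\cP_i(L)).
\end{equation}

\begin{prop}\label{prop:orth}
Let $L$ be minimal, with $\Sel_i(L)=\kappa z_i$, and let $c_i\in\cP_i(L)^G$ for $3\le i\le r$. Then
\[
\Lambda\bigl(\loc(z_1),\loc(z_2),\loc(c_3),\dots,\loc(c_r)\bigr)=0.
\]
\end{prop}

\begin{proof}
The ring $R=\kappa[G]$ is local and self-injective. Write $\#$ for its involution $\gamma\mapsto\gamma^{-1}$. Extend the bilinear form $b(x,x')=\Lambda(x,x',\loc(c_3),\dots,\loc(c_r))$ to an $R$-bilinear form.

Let $i\in\{1,2\}$. By Lemma~\ref{lem:big}, the socle of $\cN_i(L)$ is $\kappa z_i$. We may therefore identify $\cN_i(L)$ with an ideal $I_i$ of $R$, so that $z_i$ corresponds to $\sum_{\gamma\in G}\gamma$. The map
\[
\iota_i\colon I_i\to W_i\otimes R,\qquad P\mapsto\sum_\gamma\loc(\gamma P)\otimes\gamma^{-1},
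\]
is $R$-linear. As $W_i\otimes R$ is injective, $\iota_i$ is multiplication by some $Z_i\in W_i\otimes R$. Evaluating at $z_i$ shows that the augmentation of $Z_i$ is $\loc(z_i)$.

For $P\in I_1$ and $P'\in I_2$, the coefficient of $h\in G$ in $b(\iota_1P,(\iota_2P')^\#)$ is
\[
\sum_\gamma b\bigl(\loc(\gamma P),\loc(\gamma hP')\bigr).
\]
This vanishes by \eqref{eq:law}, because the $c_i$ are invariant. Hence $I_1I_2^\#\cdot b(Z_1,Z_2^\#)=0$. If $b(\loc(z_1),\loc(z_2))\ne0$, then $b(Z_1,Z_2^\#)$ is a unit, and $I_2^\#$ lies in the annihilator of $I_1$. That annihilator has dimension $|G|-\dim I_1$. This is impossible, since both ideals have dimension greater than $|G|/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recip}]
Suppose that $\lambda_{K_w}\ne0$ at three non-split places $w_1,w_2,w_3$. Each $w_j$ splits completely in $H/K$, so the summand of $W_i$ at $w_j$ is isomorphic to $E_i(K_{w_j})\otimes\kappa$. Since $\chi_1\cdots\chi_r=1$, the restriction of $\Lambda$ to these summands is $|\Delta|\lambda_{K_{w_j}}$. We may thus choose $P_i^j\in W_i$, supported at $w_j$, with $\Lambda(P_1^j,\dots,P_r^j)=1$. For $i\ge3$, put $a_i=P_i^1+P_i^2+P_i^3$, and set
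\[
b(x,x')=\Lambda(x,x',a_3,\dots,a_r).
\]
Then $(b(P_1^j,P_2^{j'}))_{j,j'}$ is the identity matrix.

Take a minimal field $L_0$. Apply Proposition~\ref{prop:move}(ii), with these $a_i$ for $i\ge3$ and with zero for $i=1,2$, to obtain a minimal field $L_1\supset L_0$. By Lemma~\ref{lem:big}, both $\Sel_i(L_0)$ and $\Sel_i(L_1)$ lie in $\cP_i(L_1)$. Hence for $i\ge3$ there is an invariant class $c_i\in\cP_i(L_1)$ with $\loc(c_i)=a_i$.

For $i=1,2$, let $x_i$ be the localization of a generator of $\Sel_i(L_1)$. Proposition~\ref{prop:orth} gives $b(x_1,x_2)=0$. In the span of the $P_1^j$, the vectors $a_1$ with $b(a_1,x_2)=0$ form a subspace of dimension at least two. The same is true of the vectors $a_2$ in the span of the $P_2^j$ with $b(x_1,a_2)=0$. The form $b$ pairs the two three-dimensional spans perfectly, so we can choose such $a_1$ and $a_2$ with $b(a_1,a_2)\ne0$.

Apply Proposition~\ref{prop:move}(ii) to $L_1$ and $a_1,\dots,a_r$. We obtain a minimal field $L_2\supset L_1$ whose first two Selmer groups have generators localizing to $a_i+s_ix_i$, with $s_i\in\kappa$. Proposition~\ref{prop:orth}, applied to $L_2$ and the restrictions of the $c_i$, gives
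\[
0=b(a_1+s_1x_1,\,a_2+s_2x_2)=b(a_1,a_2).
\]
This is a contradiction.
\end{proof}

\begin{rem}\label{rem:r2}
For $r=2$, the relation $\chi_1\chi_2=1$ forces $M_2=M_1'$ when $E_1=E_2$. The two Selmer groups then cannot be moved independently. This is why the argument does not apply to $E\times E$.
\end{rem}

\subsection{Choosing the base field}
We return to the notation of the introduction.

\begin{lem}\label{lem:F}
Let $v$ be a finite place of $k$ and $k'/k_v$ a finite extension. Let $\ell$ be a prime that splits completely in $k$, with $v\nmid\ell$. There is a totally real extension $F/k$ of odd degree greater than one such that:
\begin{enumerate}
\item[(a)] $F$ is linearly disjoint from $k(A[p])$ over $k$;
\item[(b)] $F$ has four places above $v$ with completion $k_v$-isomorphic to $k'$, and a place with completion $\Q_\ell$;
\item[(c)] every $E_i$ is modular over $F$.
\end{enumerate}
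\end{lem}

\begin{proof}
By \cite[Lemma 4.1.2]{CHT}, a solvable Galois extension can be chosen with prescribed completions at finitely many places and linearly disjoint from a given finite extension. So there is a totally real solvable Galois extension $F_0/k$, linearly disjoint from $k(A[p])$, whose completions above $v$ contain $k'$. Let $\Gamma$ be its Galois group.

Choose four primes $\fr_1,\dots,\fr_4$ of $k$, prime to $3v\ell$, that split completely in $F_0(\mu_3)$ and are unramified in $k(A[p])$. By the Grunwald--Wang theorem, for each $j$ there is a cyclic cubic extension of $F_0$ with the following properties. It is split above $v$ and $\ell$, ramified at one prime above $\fr_j$, and unramified at all other primes above $\fr_1,\dots,\fr_4$. Let $\tilde F$ be the normal closure over $k$ of the compositum of these four extensions. It is totally real. The group $V=\Gal(\tilde F/F_0)$ is isomorphic to $\F_3[\Gamma]^4$ and is generated by the inertia groups above the $\fr_j$. Hence $\tilde F\cap k(A[p])=k$.

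Since $V$ is a cohomologically trivial $\Gamma$-module, we have $\Gal(\tilde F/k)=V\rtimes\Gamma$, and the decomposition groups above $v$ and $\ell$ are conjugate into $\Gamma$. Put $F=\tilde F^\Gamma$. It has degree $|V|$ over $k$ and satisfies (a). Its places above $v$ correspond to the orbits on $V$ of a decomposition group $\Gamma_v\subseteq\Gamma$. Let $\Gamma'\subseteq\Gamma_v$ correspond to $k'$. The vectors $\sum_{h\in\Gamma'}h$ in the four summands of $V$ lie in distinct orbits and have stabilizer $\Gamma'$. They give the four places in (b), and the zero vector gives the place above $\ell$.

Finally, $E_i$ is modular over $\tilde F$ by solvable base change. Its Tate module is irreducible over $\tilde F$, so modularity descends along the solvable Galois extension $\tilde F/F$; see \cite[\S1]{BLGHT}.
\end{proof}

\subsection{Concluding the proofs}

\begin{proof}[Proof of Theorem~\ref{thmA}]
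A homomorphism of abelian groups that is surjective modulo $p$ induces a surjection on $p$-adic completions. Let $S_0$ be the set of finite places of $k$ that divide $2p$ or at which some $E_i$ has bad reduction. By Lemma~\ref{lem:local}(i), it suffices to show that $T(X)$ surjects onto $\bigoplus_{v\in S_0}T(X_v)/p$.

Suppose that it does not. Then there are linear forms $\lambda_v\colon T(X_v)\to\F_p$ for $v\in S_0$, not all zero, whose sum vanishes on $T(X)$. By Lemma~\ref{lem:local}(ii), there are $v\in S_0$, a finite extension $k'/k_v$, a datum $d'$ over $k'$ and a quadratic extension $k''/k'$ such that
\[
(P_1,\dots,P_r)\mapsto\lambda_v\bigl(N_{k''/k_v}\{P_1,\dots,P_r\}_{d'}\bigr)
\]
is not identically zero on $\prod_iE_i^{d'}(k'')$.

Choose $\ell>p+1$ as in Lemma~\ref{lem:ell}, not lying below a place of $S_0$. Let $F$ be given by Lemma~\ref{lem:F}, with places $w_1,\dots,w_4$ above $v$ and $\fp$ above $\ell$. If $X=A$, put $d=1$. If $X=Y$, choose $d\in D(F)$ close to $d'$ at each $w_j$ and close to $1$ at $\fp$. The curves $E_i^d/F$ are modular and have good reduction at $\fp$, and their $p$-torsion modules are absolutely irreducible.

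Choose a totally imaginary quadratic extension $K/F$ with $K_{w_j}\cong k''$ over $F_{w_j}\cong k'$ for all four $j$. We require that it splits at $\fp$ and at all other places where some $E_i^d$ has bad reduction. We also require that it ramifies at some place of good reduction prime to $p$, which ensures (H1). Each $\Sigma_i$ is contained in $\{w_1,\dots,w_4\}$, and the local data at these four places are isomorphic. So $\Sigma_i$ has $0$ or $4$ elements, and (H2) holds. Hypothesis (H3) holds by construction. Take $S$ as in \S\ref{ss:setting}, containing all places above $S_0$.

For $w\in S$ above a place $v_0\in S_0$ and a finite extension $F'/F_w$, define
\[
\lambda_{F'}(P_1,\dots,P_r)=\lambda_{v_0}\bigl(N_{F'/k_{v_0}}\{P_1,\dots,P_r\}_d\bigr).
\]
For the other $w\in S$, put $\lambda_{F'}=0$. The norm to $k$ of a global symbol lies in $T(X)$, so $\lambda$ is a reciprocity law for the curves $E_i^d$. It is non-zero on each of $K_{w_1},\dots,K_{w_4}$, which contradicts Theorem~\ref{thm:recip}.
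\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CY}]
Let $o\in\CH_0(Y)$ be the class of degree one from Lemma~\ref{lem:gen}. Take an element of the middle term of the pro-$p$ part of \eqref{E} that is orthogonal to $\Br(Y)$. It is then orthogonal to $\Br(k)$. By class field theory, its local degrees come from a single $n\in\Z_p$. After subtracting $no$, we obtain an element of the target of Theorem~\ref{thmA}, which is therefore global. This proves $(\mathrm E_p)$. The second assertion follows by taking the product over all $p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prod}]
The commuting idempotents $e_{i*}$ act on the complex \eqref{E} for $A$. It is thus the direct sum, over the subsets $I\subseteq\{1,\dots,r\}$, of the images of
\[
\prod_{i\in I}(1-e_{i*})\prod_{i\notin I}e_{i*}.
\]
The summand indexed by $I$ is isomorphic to the summand with the same index for any partial product that includes the factors in $I$. If $|I|\ge3$, the first map in the pro-$p$ part of this summand is surjective, by Theorem~\ref{thmA} for $\prod_{i\in I}E_i$. So that part is exact. The summands with $|I|\le2$ are precisely those occurring in the complexes for the surfaces $E_i\times E_j$.
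\end{proof}

\end{document}
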